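# Measure rigidity on the circle for semigroups of subpolynomial growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Lebesgue measure is the only atomless probability measure on the circle invariant under a multiplicative semigroup of integers, as soon as the semigroup has at least $\exp((\log x)^{15/16})$ elements up to $x$ for all large $x$. For semigroups generated by primes, $15/16$ can be replaced by any exponent larger than $(\sqrt5-1)/2$. No entropy assumption is made. The best growth condition previously known, due to Einsiedler and Fish, required $x^\alpha$ elements.

We deduce that the periodic orbits of these semigroups equidistribute.

## 1. Introduction

Let $\lambda$ be the Lebesgue measure on $\mathbb S^1=\mathbb R/\mathbb Z$, and let $\Phi_d(x)=dx \bmod 1$. Each map $\Phi_d$ has a wealth of invariant measures, but two of them are expected to share very few.

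**Conjecture (Furstenberg).** *If $d,d'$ are multiplicatively independent, then $\lambda$ is the only atomless probability measure preserved by $\Phi_d$ and $\Phi_{d'}$.*

Rudolph [Rud] and Johnson [Joh] proved this for ergodic measures of positive entropy; see [BLMV, BJ] for effective versions. The zero entropy case is open, although Hochman [Hoc] recently obtained density of typical orbits in that setting.

Kloeckner [Klo] showed that linearizing the problem does not help. The derivatives of the maps $\Phi_{d\#}$ at $\lambda$, taken in Wasserstein space, have common fixed vectors (see [FGR] for tori). He raised the possibility of integrating these vectors into atomless invariant measures, and noted that this cannot be done for large semigroups. Here we ask how large a semigroup has to be.

Call a multiplicative semigroup $\Sigma\subset\mathbb N$ *rigid* if every probability measure that is invariant and ergodic under $(\Phi_d)_{d\in\Sigma}$ is either $\lambda$ or finitely supported. By ergodic decomposition, $\lambda$ is then the only invariant measure giving no mass to $\mathbb Q/\mathbb Z$, and in particular the only atomless one. Write
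$$A(N)=\#\big(\Sigma\cap[1,e^N]\big).$$

Einsiedler and Fish [EF] proved that $\Sigma$ is rigid if $A(N)\ge e^{\alpha N}$ for some $\alpha>0$ and all large $N$. Their argument shows that an orbit has too many points for the entropy to vanish, so it stops exactly at this growth rate. Huang [Hua] treats $\Phi_p$-ergodic measures under some much thinner semigroups, built from generators of the special form $p^j+l$. To our knowledge, no growth condition weaker than that of [EF] was known to suffice. We shall work with the condition
$$A(N)\ge \exp(N^\theta)\quad\text{for all large }N. \tag{$G_\theta$}$$

### 1.1. A model case: prime generators

**Theorem 1.1.** *A semigroup generated by primes which satisfies $(G_\theta)$ for some $\theta>(\sqrt5-1)/2$ is rigid.*

### 1.2. General semigroups

Our main result makes no arithmetic assumption.

**Theorem 1.2.** *Every semigroup satisfying $(G_{15/16})$ is rigid.*

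In terms of generators, a power of $\log x$ independent multipliers below $x$ is therefore enough, whatever they are.

**Corollary 1.3.** *Let $(d_n)$ be either a sequence of distinct primes with $d_n\le\exp(n^{3/5})$ for large $n$, or a sequence of multiplicatively independent positive integers with $d_n\le \exp(n^{1/16})$ for large $n$. Then $\lambda$ is the only atomless probability measure invariant under all the $\Phi_{d_n}$.*

These results do not settle Furstenberg's conjecture, since $A(N)$ is polynomial in $N$ for a finitely generated semigroup. The following intermediate problem also remains open.

**Question.** Does $(G_\theta)$ imply rigidity for every $\theta>0$?

### 1.3. Periodic and infinitesimally invariant measures

**Corollary 1.4.** *Let $\Sigma$ be as in Theorem 1.1 or 1.2. Every sequence of pairwise distinct ergodic $\Sigma$-invariant measures converges weakly to $\lambda$. In particular, let $q\to\infty$ among integers coprime to all elements of $\Sigma$. Then the finite sets $\{sa/q \bmod 1: s\in\Sigma\}$ equidistribute, uniformly in $a$ coprime to $q$.*

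The growth condition only guarantees about $\exp((\log q)^\theta)$ points in these sets.

**Remark 1.5.** By [Klo], the derivative of $\Phi_{d\#}$ at $\lambda$ sends $\sum a_n\cos(2\pi nx)$ to $\sum d\,a_{dn}\cos(2\pi nx)$. Let $G\subset\mathbb Q_{>0}$ be the group generated by $\Sigma$. For each $j\in\mathbb N$, the vector $\sum_{n\in jG\cap\mathbb N}n^{-1}\cos(2\pi nx)$ is fixed by all these derivatives, $d\in\Sigma$. When $G$ has infinite index, as it does for a sparse set of primes, the common fixed space is thus infinite-dimensional. For the semigroups of our theorems, none of its non-zero vectors is tangent to a curve of atomless invariant measures.

### 1.4. The method

Suppose that $\mu$ is invariant, has zero entropy and gives no mass to the rationals. We lift it to the adelic solenoid, where a point has digits at every place.

Let $r\in G$ be congruent to $1$ modulo $Q$. Then $n\mapsto r^n$ is an arithmetic progression modulo $Q^2$. The difference of two typical points lies in a set of small length, which can contain most of a long progression only if its step is nearly rational. We deduce in Section 4 that typical points which agree to a moderate precision also share further digits at the primes dividing $Q$.

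In Sections 5 and 6 we use this to predict many digits from few. Section 3 shows that so efficient a prediction is impossible.

Several ingredients are borrowed. The linearization of $r^n$ is Postnikov's classical device, and the same $p$-adic structure underlies Host's proof [Hos] of Rudolph's theorem. The pigeonhole argument in Corollary 3.5 is that of [EF]. Lemma 2.2 is Lewis's change of density [Lew]. The path in Section 6 is the rotation used in the Maurey–Pisier proof of Gaussian concentration.

### 1.5. Background and notation

We rely on two results.

*The Rudolph–Johnson theorem* [Rud, Joh]. Suppose that $\Sigma$ contains two multiplicatively independent integers. Then an ergodic $\Sigma$-invariant probability measure other than $\lambda$ has zero entropy for every $\Phi_d$, $d\in\Sigma$.

*Gaussian concentration* [Led]. If $Z$ is a standard Gaussian vector and $f$ is $\sigma$-Lipschitz, then $\mathbb P(f(Z)\ge\mathbb Ef(Z)+t)\le e^{-t^2/2\sigma^2}$ for $t\geq 0$.

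From now on $\Sigma$ satisfies $(G_\theta)$ for some $0<\theta<1$, and $G$ is the group it generates.

The letter $v$ denotes a place of $\mathbb Q$, that is, a prime or $\infty$. Let $\mathbb A$ be the ring of adeles and $X=\mathbb A/\mathbb Q$. The group $\mathbb Q^*$ acts on the compact group $X$ by automorphisms. A *lift* of $x\in X$ is an adele $\xi$ representing it. An adele is *integral* if $|\xi|_p\le1$ for all primes $p$.

Every $x$ has an integral lift, unique up to $\mathbb Z$. Its real coordinate defines a surjective homomorphism $\mathrm{pr}:X\to\mathbb S^1$. By the Markov–Kakutani theorem, every $\Sigma$-invariant probability measure on $\mathbb S^1$ is the projection of a $G$-invariant one on $X$.

Let $P$ be a finite set of places containing $\infty$, let $B\ge0$, and put $n=\prod_{p\in P}p^{\lceil B/\log p\rceil}$. Cut the circle into $\lceil ne^B\rceil$ equal arcs, and partition $X$ according to the arc containing $\mathrm{pr}(x/n)$. We call the pieces *$(P,B)$-cells*. If $x,x'$ lie in the same cell, then $x-x'$ has an integral lift with $|\xi|_v\le e^{-B}$ for all $v\in P$. Moreover,
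$$\log\#\{(P,B)\text{-cells}\}\le |P|\,B+\sum_{p\in P}\log p+1. \tag{1}$$

## 2. Gaussian multipliers

We view $\mathbb Q_{>0}$ as a subgroup of the real vector space with basis the primes. Products of rationals thus correspond to sums of vectors. The maps $g\mapsto\log|g|_v$ extend to linear forms $\ell_v$ with $\sum_v\ell_v=0$, and
$$\|w\|=\sum_v\ell_v(w)^+=\frac12\sum_v|\ell_v(w)|$$
is a norm satisfying $|\ell_v(w)|\le\|w\|$. For a reduced fraction we have $\|a/b\|=\log\max(a,b)$. Hence at most $e^{2B}$ positive rationals have norm at most $B$.

Let $q_1$ be the least element of $\Sigma\setminus\{1\}$, and let $q_n$ be the least element of $\Sigma$ outside the span of $q_1,\dots,q_{n-1}$. Let $V_k$ be the span of $q_1,\dots,q_k$, and put $\rho_k=\sum_{n\le k}\log q_n$. Rounding down the coordinates of $w\in V_k$ in this basis gives an element $\lfloor w\rfloor\in G$ at distance at most $\rho_k$ from $w$.

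**Lemma 2.1.** *The sequence $(q_n)$ is infinite, and $\rho_k\le k^{1+1/\theta+o(1)}$.*

*Proof.* Let $k(L)$ be the dimension of the span of $\Sigma\cap[1,e^L]$. Some $k(L)$ of the $p$-adic valuations are coordinates on this span, and each takes at most $1+2L$ values on $\Sigma\cap[1,e^L]$. Thus $L^\theta\le k(L)\log(1+2L)$ for large $L$. Since $\log q_{k(L)}\le L$, we get $\log q_n\le n^{1/\theta+o(1)}$. ∎

If $S$ is a centered Gaussian vector in some $V_k$, we write $\sigma_v(S)$ for the standard deviation of $\ell_v(S)$. Then
$$\sum_v\sigma_v(S)=\sqrt{2\pi}\;\mathbb E\|S\|. \tag{2}$$

**Lemma 2.2.** *Let $k\ge1$, $N>0$ and $\sigma=2N/\sqrt k$. There is a centered Gaussian vector $\Gamma$ in $V_k$ such that $\mathbb E\|\Gamma\|=N$, $\sigma_v(\Gamma)\le\sigma$ for all $v$, and*
$$\mathbb P\big(f(\Gamma)\ge\mathbb Ef(\Gamma)+t\big)\le e^{-t^2/2\sigma^2} \tag{3}$$
*for all $t\ge0$ and all $f$ that are $1$-Lipschitz for $\|\cdot\|$.*

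We say that such a vector has *type $(k,N)$*.

*Proof.* Consider the finitely many $\ell_v$ that do not vanish on $V_k$; they span $V_k^*$. The positive semidefinite forms $|\cdot|^2$ on $V_k^*$ with $\sum|\ell_v|\le k$ make up a compact set. Choose one of maximal determinant. It is definite and satisfies $\sum|\ell_v|=k$.

The Lagrange condition says that $\sum\ell_v\otimes\ell_v/|\ell_v|$ is a multiple of the identity, and the trace shows that it is the identity. For the dual Euclidean norm on $V_k$ we therefore have
$$2\|w\|\le\Big(\sum|\ell_v|\Big)^{1/2}\Big(\sum\frac{\ell_v(w)^2}{|\ell_v|}\Big)^{1/2}=\sqrt k\,|w|.$$
By (2), the standard Gaussian vector $Z$ of this Euclidean space has $\mathbb E\|Z\|=k/\sqrt{2\pi}$. Put $\Gamma=\sqrt{2\pi}NZ/k$. The map $Z\mapsto\Gamma$ is $\sigma$-Lipschitz from $|\cdot|$ to $\|\cdot\|$, which gives all the claims. ∎

## 3. Invariant measures avoid neighbourhoods of the rationals

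Entropy plays no role in this section.

### 3.1. A random walk

Put $N_j=1.01^j$. Let $\Gamma_1,\Gamma_2,\dots$ be independent, with $\Gamma_j$ of type $(j,N_j)$, and set
$$S_j=\Gamma_1+\dots+\Gamma_j,\qquad g_j=\lfloor\Gamma_j\rfloor,\qquad g_{i,J}=g_{i+1}\cdots g_J .$$
By Lemma 2.1, $\rho_j=o(N_j)$. By (2) and the triangle inequality in $\ell^2$, we have $\mathbb E\|S_j\|\ge(\sum_{i\le j}N_i^2)^{1/2}$. Since $(1-1.01^{-2})^{-1}>50$, for large $j$ we obtain
$$7N_j\le\mathbb E\|S_j\|\le101N_j. \tag{4}$$

For an adele $\xi$ and a vector $w$, define
$$h_w(\xi)=\sum_v\big(\log|\xi|_v+\ell_v(w)\big)^+,\qquad h=h_0,\qquad F_j(\xi)=\mathbb E\,h_{S_j}(\xi).$$
The function $w\mapsto h_w(\xi)$ is $1$-Lipschitz, and $h_w(g\xi)=h_{w+g}(\xi)$ for $g\in\mathbb Q_{>0}$. Hence $|F_j(g\xi)-F_j(\xi)|\le\|g\|$. We call $\xi$ *$j$-small* if $F_j(\xi)\le N_j$.

**Lemma 3.1.** *For large $j$, each point of $X$ has at most one lift with $F_j\le3N_j$.*

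*Proof.* Two such lifts would have a difference $u=\xi-\xi'\in\mathbb Q^*$, which we may assume positive. Applying the triangle inequality at each place,
$$\|w+u\|=h_w(u)\le h_w(\xi)+h_w(\xi')+\log2 .$$
As $S_j$ is symmetric, $\mathbb E\|S_j+u\|\ge\mathbb E\|S_j\|$. So $7N_j\le6N_j+\log2$, which fails for large $j$. ∎

**Lemma 3.2.** *For all large $j$ and all $\xi$,*
$$F_j(\xi)\le\sum_v\big(\log|\xi|_v+4\sigma_v(S_j)\big)^++\frac{N_j}2. \tag{5}$$
*Moreover, there is a positive integer $n_j$ such that $n_j\xi$ is $j$-small whenever $|\xi|_\infty\le e^{-1100N_j}$ and $h(\xi)\le N_j/2$.*

*Proof.* Write $\sigma_v=\sigma_v(S_j)$. By (2) and (4), $\sum\sigma_v\le254N_j$. Also $\mathbb E(\ell_v(S_j)-4\sigma_v)^+\le10^{-3}\sigma_v$, and (5) follows.

Let $n_j=\prod_pp^{\lceil4\sigma_p/\log p\rceil}$. Then $\log n_j+4\sigma_\infty\le1016N_j+\rho_j\le1100N_j$. In (5) applied to $n_j\xi$, the real term vanishes and the terms at the primes add up to at most $h(\xi)$. ∎

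The next statement says that, with high probability, the walk produces no new small lift.

**Proposition 3.3.** *There are numbers $\eta_i\to0$ such that for all large $i$, all $J>i$ and all $x\in X$, the following holds with probability at least $1-\eta_i$: every lift $\xi$ of $x$ for which $g_{i,J}\xi$ is $i$-small is itself $J$-small.*

*Proof.* Consider first a single step, $i=j$ and $J=j+1$, with $j$ so large that $\rho_{j+1}\le N_j/200$. By (3), we have $\|g_{j+1}\|\le2N_j$ outside an event of probability at most $e^{-c_0j}$, where $c_0>0$ is absolute.

Suppose that this bound holds and that $g_{j+1}\xi$ is $j$-small. Then $F_j(\xi)\le3N_j$. By Lemma 3.1 there is at most one such lift $\xi_0$ of $x$, and it does not depend on $g_{j+1}$. We may assume that $\xi_0$ exists and is not $(j+1)$-small.

The function $f(w)=\mathbb E\,h_{S_j+w}(\xi_0)$ is $1$-Lipschitz, and
$$\mathbb Ef(\Gamma_{j+1})=F_{j+1}(\xi_0)>1.01N_j .$$
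If $g_{j+1}\xi_0$ is $j$-small, then $f(\Gamma_{j+1})\le N_j+\rho_{j+1}\le1.005N_j$. By (3) applied to $-f$, this has probability at most $e^{-c_0j}$, after decreasing $c_0$. A single step therefore fails with probability at most $2e^{-c_0j}$, uniformly in $x$.

In general, failure gives a lift $\xi$ and an index $i\le j<J$ such that $g_{j,J}\xi$ is $j$-small while $g_{j+1,J}\xi$ is not $(j+1)$-small. Condition on $g_{j+1,J}$ and apply the single step to the point $g_{j+1,J}x$. We can take $\eta_i=\sum_{j\ge i}2e^{-c_0j}$. ∎

### 3.2. Two consequences

Fix $c=10^{-4}$ and define
$$\begin{aligned}
M(N)&=\{x\in X:\ x\text{ has a lift with }|\xi|_\infty\le e^{-N},\ h(\xi)\le cN\},\\
M'(N)&=\{x\in X:\ x\text{ has a lift with }0<|\xi|_\infty\le e^{-N},\ h(\xi)\le 2cN\}.
\end{aligned}$$
Thus $x\in M(N)$ when $\mathrm{pr}(x)$ is within $e^{-N}$ of a rational with denominator at most $e^{cN}$.

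**Proposition 3.4.** *We have $\nu(M'(N))\to0$ as $N\to\infty$, uniformly over all $G$-invariant probability measures $\nu$ on $X$.*

*Proof.* Let $i$ be maximal with $1100N_i\le N$, so that $2cN\le N_i/2$. We show that $\nu(M'(N))\le\eta_i$. For $0<\delta<1$, define $M_\delta$ like $M'(N)$, with the extra requirement $|\xi|_\infty\ge\delta$.

Fix an integer $m\geq1$, then $J>i$ with $N_J\ge m\log q_1$. Let $g=g_{i,J}$, and let $t$ be independent of $g$ and uniform in $\{0,\dots,m-1\}$. Fix $x\in X$.

If $gq_1^tx\in M_\delta$, write the corresponding lift as $gq_1^t\xi$, where $\xi$ lifts $x$. By Lemma 3.2, $gn_iq_1^t\xi$ is $i$-small. Apply Proposition 3.3 to $n_iq_1^tx$, conditionally on $t$. Outside an event of probability at most $\eta_i$, the adele $n_iq_1^t\xi$ is $J$-small, and hence $F_J(n_i\xi)\le2N_J$. By Lemma 3.1, this determines $\xi$ independently of $g$ and $t$.

For this $\xi$ and any given $g$, the inequalities $\delta\le gq_1^t|\xi|_\infty\le1$ hold for at most $1+\log_2(1/\delta)$ values of $t$. Integrating over $x$ and using invariance,
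$$\nu(M_\delta)\le\eta_i+\frac{1+\log_2(1/\delta)}m .$$
Let $m\to\infty$, and then $\delta\to0$. ∎

**Corollary 3.5.** *Let $\mu$ be a $G$-invariant probability measure on $X$ whose projection gives no mass to $\mathbb Q/\mathbb Z$, and let $N$ be large in terms of $\Sigma$. Let $u\in\mathbb Q^*$, and let $Y$ be a Borel set with $\mu(Y)\ge1/2$, partitioned into at most $A(cN)/4$ classes. Then some class contains points $x,x'$ with $u(x-x')\notin M(N)$.*

*Proof.* Suppose not. The proportion of $s\in\Sigma\cap[1,e^{cN}]$ such that $sx\in Y$ has $\mu$-mean at least $1/2$. It therefore exceeds $1/4$ on a set of measure at least $1/3$.

For $x$ in this set there are $s>s'$ with $sx$ and $s'x$ in the same class, so that $(s-s')ux\in M(N)$. Dividing the corresponding lift by $s-s'$ gives a lift of $ux$ with $|\xi|_\infty\le e^{-N}$ and $h(\xi)\le2cN$. Its real coordinate is non-zero unless $\mathrm{pr}(x)$ is rational. The image of $\mu$ under $x\mapsto ux$ is $G$-invariant and gives mass at least $1/3$ to $M'(N)$. This contradicts Proposition 3.4. ∎

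## 4. Predicting digits in zero entropy

Let $\mu\ne\lambda$ be an ergodic $\Sigma$-invariant measure. Suppose that it has atoms. Those of maximal mass form a finite set which each $\Phi_d$, $d\in\Sigma$, maps into itself, and ergodicity shows that this set carries $\mu$. In view of the Rudolph–Johnson theorem, Theorems 1.1 and 1.2 will thus follow if we refute the following.

**Standing assumption (Sections 4–6).** *There is a $G$-invariant probability measure $\mu$ on $X$ whose projection $\bar\mu$ has zero entropy for $\Phi_{q_1}$ and gives no mass to $\mathbb Q/\mathbb Z$.*

### 4.1. Two elementary lemmas

Put $H(L)=(L\log^2L)^{1/\theta}$.

**Lemma 4.1.** *For large $L$ and every positive integer $Q\le e^L$, there is a reduced fraction $r=a/b\in G\setminus\{1\}$ with $Q\mid a-b$ and $\|r\|\le H(L)$.*

*Proof.* Write each $s\in\Sigma\cap[1,e^{H(L)}]$ as $s_1s_2$, where $s_1$ is composed of primes dividing $Q$ and $s_2$ is coprime to $Q$. The pair $(s_1,\ s_2\bmod Q)$ takes at most $(1+2H(L))^{2L}e^L=e^{O(L\log L)}$ values. There are at least $e^{L\log^2L}$ elements $s$, so two of them give the same pair. Let $r$ be their ratio. ∎

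**Lemma 4.2.** *For every $\varepsilon>0$ there are a Borel set $U\subset\mathbb S^1$ with $\bar\mu(U)\ge1-\varepsilon$, numbers $\delta\in(0,1)$ and $C>0$, and an integer $D\ge1$ with the following property. Let $T\ge1$ be an integer and $\alpha,\beta\in\mathbb S^1$. If $\alpha+n\beta$ is within $\delta$ of $U-U$ for at least half of the integers $0\le n<T$, then $D\beta$ is within $C/T$ of $0$.*

*Proof.* The partition into $q_1^l$ equal arcs has entropy $o(l)$. For large $l$, the union $U$ of the arcs of mass at least $q_1^{-l/4}$ therefore has mass at least $1-\varepsilon$. Put $\delta=q_1^{-l}$. The closed $\delta$-neighbourhood $K$ of $U-U$ has length at most $4q_1^{-l/2}$, which we may assume is less than $1/8$.

Choose a trigonometric polynomial $f\ge\mathbf 1_K$ with $\int f\,d\lambda\le1/4$. Its average along the progression is at least $1/2$. Hence, for some $0<|m|\le\deg f$,
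$$\Big|\frac1T\sum_{n<T}e^{2\pi imn\beta}\Big|\ge\frac1{4\|\hat f\|_1}.$$
So $m\beta$ is within $2\|\hat f\|_1/T$ of $0$. Take $D=(\deg f)!$ and $C=2D\|\hat f\|_1$. ∎

### 4.2. The main estimate

**Proposition 4.3.** *Let $\varepsilon>0$. There are integers $T,C_1\ge2$ and, for each large $H$, a finite set of places $P_H\ni\infty$ with $\sum_{p\in P_H}\log p\le(\log H)^{O(1)}$, such that the following holds.*

*Let $r=a/b\in G\setminus\{1\}$ be a reduced fraction with $\|r\|\le H$, and put $\kappa=(a-b)/b^T$. There is a Borel set $\Omega_r\subset X$ with $\mu(\Omega_r)\ge1-\varepsilon$ such that, whenever $x,x'\in\Omega_r$ and $\zeta$ is a lift of $\kappa(x-x')$ satisfying*

1. *$|\zeta|_v\le e^{-C_1H}$ for all $v\in P_H$,*
2. *$(a-b)\zeta$ is integral,*

*the adele $\zeta$ is itself integral.*

*Proof.* Take $U,\delta,C,D$ from Lemma 4.2, applied with $\varepsilon/100$. Fix $i$ so large that the statements of Section 3.1 apply from index $i$ on, that $\rho_j\le N_j$ for $j\ge i$, and that $\eta_i\le1/10$. Choose $T\ge2$ with $C/T\le e^{-1100N_i}$, and put $C_1=T+6000$.

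Given a large $H$, let $J$ be minimal with $N_J\ge2H$. Then $i<J=O(\log H)$ and $N_J\le2.02H$. Let $P_H$ consist of $\infty$ and the primes dividing $Dq_1\cdots q_J$. Lemma 2.1 gives the stated bound on $P_H$. The random element $g=g_{i,J}$ is a unit outside $P_H$, and $\mathbb E\|g\|\le 202N_J\le500H$.

Let $n$ be uniform in $\{0,\dots,T-1\}$ and independent of $g$. Define
$$\Omega_r=\big\{x:\ \mathbb P\big(\mathrm{pr}(gr^nx)\notin U\big)\le1/100\big\}.$$
Invariance and Markov's inequality give $\mu(\Omega_r)\ge1-\varepsilon$.

Now let $x,x',\zeta$ be as in the statement. Put $z=x-x'$ and $y=n_iDb^{T-1}\kappa z$. The following properties fail with probability at most $0.04$, $0.1$ and $0.1$ respectively, so we can fix a value of $g$ having all three:

- (a) $\mathrm{pr}(gr^nz)\in U-U$ for at least half of the integers $0\le n<T$;
- (b) $\|g\|\le5000H$;
- (c) every lift $\omega$ of $y$ for which $g\omega$ is $i$-small is $J$-small.

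*The progression.* Expanding $r^n$ at $1$ gives, for $0\le n<T$,
$$r^n=1+nb^{T-1}\kappa+e_n(a-b)\kappa,\qquad e_n=b^{T-2}\sum_{l=0}^{n-2}(n-1-l)r^l .$$
Here $e_n$ is an integer and $|e_n|\le T^2e^{TH}$. The adele $ge_n(a-b)\zeta$ is integral outside $P_H$, by hypothesis 2. At the places of $P_H$ its absolute value is at most $T^2e^{(5001+T-C_1)H}\le\delta$, by hypothesis 1 and (b). Hence $\mathrm{pr}(gr^nz)$ is within $\delta$ of
$$\mathrm{pr}(gz)+n\beta,\qquad\text{where }\beta=\mathrm{pr}(gb^{T-1}\kappa z).$$
By (a) and Lemma 4.2, the point $D\beta=\mathrm{pr}(gy/n_i)$ is within $e^{-1100N_i}$ of $0$. So $y$ has a lift $\omega$ such that $g\omega/n_i$ is integral and $|g\omega/n_i|_\infty\le e^{-1100N_i}$. By Lemma 3.2, $g\omega$ is $i$-small. By (c), $\omega$ is $J$-small.

*Identification of the lift.* Another lift of $y$ is $\omega'=n_iDb^{T-1}\zeta$. For $v\in P_H$ we have
$$\log|\omega'|_v\le-5000H\le-1016N_J\le-4\sigma_v(S_J).$$
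For $p\notin P_H$ we have $\sigma_p(S_J)=0$. Moreover $\sum_p\log^+|\omega'|_p\le\log|a-b|\le N_J/2$, by hypothesis 2. Thus (5) shows that $\omega'$ is $J$-small, and Lemma 3.1 gives $\omega'=\omega$.

It follows that $gDb^{T-1}\zeta$ is integral. If $p\notin P_H$ divides $a-b$, then $gDb^{T-1}$ is a $p$-adic unit, so $|\zeta|_p\le1$. At every other prime, $|\zeta|_p\le1$ by hypothesis 1 or 2. ∎

## 5. Rigidity in the model case

*Proof of Theorem 1.1.* We may assume $\theta<1$. Since $\theta^2+\theta>1$, there is $\tau>0$ with
$$\theta^{-2}<1+\tau<(1-\theta)^{-1}.$$

We claim that, for arbitrarily large $L$, the semigroup contains at least $2L^\tau$ primes not exceeding $e^L$. Otherwise its $n$-th prime satisfies $\log p_n\ge c'n^{1/\tau}$ for some $c'>0$. Comparing a sum with an integral then gives, for all $y>0$,
$$\log A(N)\le yN-\sum_n\log(1-p_n^{-y})\le yN+O(y^{-\tau}).$$
The choice $y=N^{-1/(1+\tau)}$ contradicts $(G_\theta)$, because $\tau/(1+\tau)<\theta$.

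Take such a large $L$. Apply Proposition 4.3 with $\varepsilon=c/8$ and $H=H(2L)$. Choose a set $\mathcal R$ of $R=\lceil L^\tau\rceil$ primes of $\Sigma$, all at most $e^L$ and outside $P_H$. Put $N=RL$.

For $p\in\mathcal R$, let $Q_p$ be a power of $p$ in $[e^L,e^{2L}]$. Lemma 4.1 provides $r_p=a_p/b_p$ of norm at most $H$ with $Q_p\mid a_p-b_p$. Let $p^{j_p}$ be the exact power of $p$ dividing $a_p-b_p$, and set
$$t_p=b_p^T\,p^{-2j_p}.$$
Since $G$ is generated by primes, it contains $b_p$, and hence $t_p$.

Let $Y$ be the set of $x$ such that $t_px\in\Omega_{r_p}$ for all but at most $2\varepsilon R$ primes $p\in\mathcal R$. Invariance and Markov's inequality give $\mu(Y)\ge1/2$. Partition $Y$ by the $(P_H,(C_1+1)H)$-cells. By (1), the logarithm of the number of classes is at most $L^{1/\theta+o(1)}$. On the other hand, $\log A(cN)\ge c^\theta L^{(1+\tau)\theta}$ and $(1+\tau)\theta>1/\theta$. So there are at most $A(cN)/4$ classes.

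Let $x,x'$ be in the same class. Then $x-x'$ has an integral lift $\xi$ with $|\xi|_v\le e^{-(C_1+1)H}$ on $P_H$. For all but at most $4\varepsilon R$ primes $p\in\mathcal R$, both $t_px$ and $t_px'$ belong to $\Omega_{r_p}$. For such a prime, apply Proposition 4.3 to these two points and to the lift
$$\zeta=\frac{a_p-b_p}{b_p^T}\,t_p\,\xi=(a_p-b_p)\,p^{-2j_p}\xi .$$
Hypothesis 1 holds because $p\notin P_H$. Hypothesis 2 holds because $p^{2j_p}$ divides $(a_p-b_p)^2$. Therefore $\zeta$ is integral, which gives $|\xi|_p\le p^{-j_p}\le Q_p^{-1}$.

Put $u=\prod_{p\in\mathcal R}Q_p^{-1}$. We obtain $|u\xi|_\infty\le e^{-N}$ and $h(u\xi)\le4\varepsilon R\cdot2L=cN$. Thus $u(x-x')\in M(N)$ for all $x,x'$ in the same class, contrary to Corollary 3.5. ∎

## 6. Rigidity for general semigroups

We now prove Theorem 1.2, so $\theta=15/16$. The group $G$ no longer allows us to move one prime at a time. Instead we apply Proposition 4.3 repeatedly along a path in $G$, with a single $r$. The orbit along this path may leave $\Omega_r$, but concentration of measure ensures that short detours bring it back.

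### 6.1. Parameters

Let $N$ be large, and set
$$k=\lfloor N^{0.38}\rfloor,\qquad m=\lfloor N^{1/8}\rfloor,\qquad\sigma=2N/\sqrt k,\qquad\Delta=\sigma\log N+\rho_k .$$
Lemma 2.1 gives $\rho_k\le N^{0.79}$, so $\Delta=N^{0.81+o(1)}$. Let $\Gamma$ have type $(k,N)$, write $\sigma_p=\sigma_p(\Gamma)$, and define
$$Q=\prod_pp^{\lceil\sigma_p\log N/(m\log p)\rceil}.$$
By (2), $\log Q\le\sqrt{2\pi}\,N\log N/m+\rho_k\le L$, where $L=N^{7/8}\log^2N$. Put $H=H(L)=N^{14/15+o(1)}$.

Lemma 4.1 provides $r=a/b$ with $Q\mid a-b$ and $\|r\|\le H$. Let $\kappa$, $C_1$, $P_H$ and $\Omega=\Omega_r$ be given by Proposition 4.3 with $\varepsilon=1/10$.

### 6.2. A path that stays close to good points

**Lemma 6.1.** *There are $\gamma_0,\dots,\gamma_m\in V_k$ and a Borel set $Y$ with $\mu(Y)\ge1/2$ such that:*

1. *$\|\gamma_0-\gamma_m\|\ge1.8N$;*
2. *$|\ell_v(\gamma_t)|\le\Delta$ for all $v$ and $t$;*
3. *$|\ell_p(\gamma_{t+1}-\gamma_t)|\le\sigma_p\log N/m$ for all $p$ and $t<m$;*
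4. *for every $x\in Y$ and every $t$, there is $s_t\in G$ at distance at most $\Delta$ from $\gamma_t$ with $s_tx\in\Omega$.*

*Proof.* Let $\Gamma'$ be an independent copy of $\Gamma$, and put
$$\gamma_t=\cos(\pi t/m)\,\Gamma+\sin(\pi t/m)\,\Gamma' .$$
Each $\gamma_t$ has the law of $\Gamma$. Each increment has the law of $2\sin(\pi/2m)\Gamma$, and $\gamma_0-\gamma_m=2\Gamma$. At most $1+2\rho_k\le N$ of the forms $\ell_v$ are non-zero on $V_k$. By (3), the Gaussian tail bound and a union bound, properties 1–3 hold with probability $1-o(1)$.

By invariance, the set of $x$ with $\mathbb P(\lfloor\Gamma\rfloor x\in\Omega)\ge1/2$ has measure at least $4/5$. For such an $x$, let $f$ be the distance to $\{w\in V_k:\lfloor w\rfloor x\in\Omega\}$. Since $f(\Gamma)=0$ with probability at least $1/2$, inequality (3) applied to $-f$ gives $\mathbb Ef(\Gamma)\le2\sigma$. Applying (3) to $f$, we get
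$$\mathbb P\big(\max_tf(\gamma_t)\ge\sigma\log N\big)\le(m+1)e^{-(\log N-2)^2/2}=o(1).$$
Outside this event, rounding provides the elements $s_t$ required for $x$.

By Fubini's theorem, some realization of the path satisfies properties 1–3, and satisfies property 4 on a set of measure at least $1/2$. ∎

### 6.3. Proof of Theorem 1.2

Fix such a path, and choose $s_0,\dots,s_m$ for each $x\in Y$. Let $d_t$ be the denominator of $Qs_{t+1}/s_t$. The vector $s_{t+1}/s_t$ is within $2\Delta$ of $\gamma_{t+1}-\gamma_t$. Property 3 and the definition of $Q$ therefore give
$$\log d_t=\sum_p\log^+|Qs_{t+1}/s_t|_p\le2\Delta .$$

Partition $Y$ according to the following data:

- (i) the sequence $s_0,\dots,s_m$;
- (ii) the $(P_H,\,C_1H+4\Delta)$-cell of $\kappa s_0x$;
- (iii) for each $t<m$, the arc containing $\mathrm{pr}(Q\kappa s_{t+1}x)$ when the circle is cut into $2d_t$ equal arcs.

Since $\|s_t/\lfloor\gamma_t\rfloor\|\le2\Delta$, each $s_t$ takes at most $e^{4\Delta}$ values. Using (1), the logarithm of the number of classes is at most
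$$O(m\Delta)+H^{1+o(1)}\le N^{0.935+o(1)}.$$
As $15/16=0.9375$, there are at most $A(cN)/4$ classes.

Let $x,x'$ be in the same class. By (ii), $\kappa(x-x')$ has a lift $\zeta$ such that $s_0\zeta$ is integral and $|s_0\zeta|_v\le e^{-C_1H-4\Delta}$ on $P_H$. Property 2 gives $|\ell_v(s_t)|\le2\Delta$, so that
$$|s_t\zeta|_v\le e^{-C_1H}\qquad(v\in P_H,\ 0\le t\le m). \tag{6}$$

*We show by induction that every $s_t\zeta$ is integral.* Assume this for some $t<m$, and put $\omega=Qs_{t+1}\zeta$. Then $d_t\omega$ is an integer multiple of $s_t\zeta$, hence integral. So $\omega-n/d_t$ is integral for some $n\in\mathbb Z$, and
$$\mathrm{pr}\big(Q\kappa s_{t+1}(x-x')\big)=\omega_\infty-n/d_t \pmod 1.$$
By (iii), this point is within $1/(2d_t)$ of $0$. By (6), $|\omega|_\infty\le e^{-H}<1/(2d_t)$. Thus $n/d_t$ is at distance less than $1/d_t$ from an integer, and so it is an integer.

It follows that $\omega$ is integral, and so is its multiple $(a-b)s_{t+1}\zeta$. The points $s_{t+1}x$ and $s_{t+1}x'$ lie in $\Omega$. By (6) and Proposition 4.3, $s_{t+1}\zeta$ is integral. This completes the induction.

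Finally, let $g=\lfloor\gamma_0\rfloor$ and $g'=\lfloor\gamma_m\rfloor$. Let $u$ be the positive rational with $|u|_p=\max(|g|_p,|g'|_p)$ for all $p$; it does not depend on the class. Since $s_0\zeta$ and $s_m\zeta$ are integral,
$$\sum_p\log^+|u\zeta|_p\le\|g/s_0\|+\|g'/s_m\|\le4\Delta\le cN .$$
The numbers $g/u$ and $g'/u$ are coprime integers. The larger one equals $e^{\|g/g'\|}\ge e^{1.8N-2\Delta}$, by property 1. By (6), both $|g\zeta|_\infty$ and $|g'\zeta|_\infty$ are at most $e^{2\Delta}$. Hence
$$|u\zeta|_\infty\le e^{4\Delta-1.8N}\le e^{-N}.$$
We have shown that $u\kappa(x-x')\in M(N)$ for all $x,x'$ in the same class. This contradicts Corollary 3.5. ∎

## 7. Sparse sequences and periodic orbits

*Proof of Corollary 1.3.* Suppose that $\log d_n\le n^\beta$ for large $n$. The $2^n$ subproducts of $d_1\cdots d_n$ are distinct, and their logarithms are at most $n^{1+\beta}+O(1)$. The semigroup generated by the $d_n$ thus satisfies $(G_\theta)$ for every $\theta<1/(1+\beta)$. Since $5/8>(\sqrt5-1)/2$ and $16/17>15/16$, Theorem 1.1 or 1.2 applies. ∎

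*Proof of Corollary 1.4.* Let $\nu$ be a weak limit of pairwise distinct ergodic measures $\nu_n$, and let $y\in\mathbb Q/\mathbb Z$. For large $N$, every $x\in X$ with $0<\mathrm{dist}(\mathrm{pr}(x),y)<e^{-N}$ belongs to $M'(N)$. The $\nu_n$ are mutually singular, so at most one of them has an atom at $y$; discard it.

Apply Proposition 3.4 to $G$-invariant lifts of the $\nu_n$. The $\nu_n$-mass of the open arc of radius $e^{-N}$ around $y$ tends to $0$ as $N\to\infty$, uniformly in $n$. Hence $\nu(\{y\})=0$. So $\nu$ is invariant and gives no mass to $\mathbb Q/\mathbb Z$, and rigidity yields $\nu=\lambda$.

For the last assertion, note that the uniform measure on $\{sa/q \bmod 1:s\in\Sigma\}$ is invariant and ergodic, and that it determines $q$. ∎

## References

[BJ] P. Burton and K. Juschenko, *Rudolph–Johnson without dynamics: endomorphic rigidity on the circle*, arXiv:2610.07317.

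[BLMV] J. Bourgain, E. Lindenstrauss, P. Michel and A. Venkatesh, *Some effective results for $\times a\times b$*, Ergodic Theory Dynam. Systems 29 (2009), 1705–1722.

[EF] M. Einsiedler and A. Fish, *Rigidity of measures invariant under the action of a multiplicative semigroup of polynomial growth on $\mathbb T$*, Ergodic Theory Dynam. Systems 30 (2010), 151–157.

[FGR] D. Finamore, A. M. de Sá Gomes and C. S. Rodrigues, *Pushforward dynamics on Wasserstein spaces and measure rigidity*, arXiv:2609.00451.

[Hoc] M. Hochman, *Dense $\times b$-orbits from $\times a$-invariant sets and measures, in zero entropy*, arXiv:2609.21481.

[Hos] B. Host, *Nombres normaux, entropie, translations*, Israel J. Math. 91 (1995), 419–428.

[Hua] H. Huang, *Fourier coefficients of $\times p$-invariant measures*, arXiv:1606.06078.

[Joh] A. S. A. Johnson, *Measures on the circle invariant under multiplication by a nonlacunary subsemigroup of the integers*, Israel J. Math. 77 (1992), 211–240.

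[Klo] B. Kloeckner, *Optimal transport and dynamics of expanding circle maps acting on measures*, consolidated version, arXiv:1006.4491.

[Led] M. Ledoux, *The Concentration of Measure Phenomenon*, Math. Surveys Monogr. 89, Amer. Math. Soc., 2001.

[Lew] D. R. Lewis, *Finite dimensional subspaces of $L_p$*, Studia Math. 63 (1978), 207–212.

[Rud] D. J. Rudolph, *$\times2$ and $\times3$ invariant measures and entropy*, Ergodic Theory Dynam. Systems 10 (1990), 395–406.
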